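\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[left=1.28in,top=.8in,right=1.28in,bottom=.8in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\XX}{\mathscr{X}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title[$u$-invariant and Hasse principle]
{The $u$-invariant of function fields of curves over dyadic complete
discretely valued fields}
\author{Claude}
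\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve over a field $K$ of
characteristic $0$ which is complete for a discrete valuation whose
residue field $\kappa$ has characteristic $2$. We show that
$4[\kappa:\kappa^2]\leq u(F)\leq 8[\kappa:\kappa^2]$. The upper bound
was conjectured by Parimala and Suresh, and both bounds are attained.
More precisely, $u(F)$ is twice the supremum of the $u$-invariants of
the residue fields of the divisorial valuations of $F$. We deduce this
from a Hasse principle for isotropy with respect to these valuations,
which was known in residue characteristic different from $2$.
\end{abstract}

\maketitle

Let $K$ be a field complete for a discrete valuation, $\kappa$ its
residue field and $F$ the function field of a curve over $K$. When
$\chr(\kappa)\neq 2$, the $u$-invariant of $F$ is controlled by the
$u$-invariants of function fields of curves over $\kappa$. This is a
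theorem of Harbater, Hartmann and Krashen (\cite[4.10]{hhk}), and it
contains the equality $u(F)=8$ for non-dyadic $p$-adic fields $K$
(\cite{ps10}). Now let $\chr(K)=0$ and $\chr(\kappa)=2$. The bound
$u(F)\leq 8$ is due to Heath-Brown and Leep (\cite{hb}, \cite{leep})
for $\kappa$ finite and to Parimala and Suresh (\cite{ps14}) for
$\kappa$ perfect. For arbitrary $\kappa$, Parimala and Suresh
conjectured in (\cite{ps14}) that $u(F)\leq 8[\kappa:\kappa^2]$. In
(\cite{ps15}) they bounded $u(F)$ by a non-effective function of
$[\kappa:\kappa^2]$, by means of uniform bounds for splitting Brauer
classes. Srimathy (\cite{srimathy}) has since lowered these uniform
bounds when $\mathrm{Br}(\kappa)$ has no $2$-torsion. Becher, Daans and
Mehmeti (\cite{bdm}) extended the theorem of Harbater, Hartmann and
Krashen to all non-dyadic henselian valuations and gave another proof
for $\kappa$ perfect, leaving the general dyadic case open. Here we
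prove the conjecture (\ref{theorem:u}).

\begin{theoremintro}
\label{intro:u}
If $\chr(K)=0$, $\chr(\kappa)=2$ and $[\kappa:\kappa^2]$ is finite,
then
$$4[\kappa:\kappa^2]\leq u(F)\leq 8[\kappa:\kappa^2].$$
\end{theoremintro}

Each of the two bounds is attained for every value of
$[\kappa:\kappa^2]$ (\ref{remark:sharp}). We obtain
Theorem~\ref{intro:u} from an exact formula. Call a discrete valuation
$w$ of $F$ {\it divisorial} if its ring dominates the valuation ring of
$K$ and its residue field $\kappa(w)$ is transcendental over $\kappa$.
Write $F_w$ for the completion of $F$ at $w$. We prove the following
(\ref{theorem:hasse}, \ref{theorem:formula}).

\begin{theoremintro}
\label{intro:hasse}
Assume only that $\chr(K)\neq 2$. A quadratic form over $F$ of
dimension at least $3$ is isotropic if and only if it is isotropic over
$F_w$ for every divisorial valuation $w$. Moreover
$$u(F)=2\sup_{w\ \mathrm{divisorial}}u(\kappa(w)).$$
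\end{theoremintro}

In this formula singular forms over $\kappa(w)$ are counted. For
$\chr(\kappa)\neq2$, the Hasse principle with respect to all discrete
valuations is a theorem of Colliot-Th\'el\`ene, Parimala and Suresh
(\cite[3.1]{ctps}), and Becher, Grimm and Gupta (\cite{bgg}) showed
that the divisorial ones suffice. The new case of
Theorem~\ref{intro:hasse} is $\chr(\kappa)=2$. It also removes the
restriction on $\chr(\kappa)$ from the theorem of Harbater, Hartmann
and Krashen (\ref{cor:strong}).

As in (\cite{bdm}), we start from the local-global principle of Mehmeti
(\ref{theorem:mehmeti}), which holds in every residue characteristic
but involves non-discrete valuations. At such a valuation $w$, if it is
dyadic, the residue forms of an anisotropic form $q$ can have total
dimension less than $\dim(q)$. No such loss occurs for finite
dimensional vector spaces over $K$. We therefore count dimensions over
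$K$ in Riemann-Roch spaces, as in the theorem of Tsen and Lang
(\cite{lang}). When $w$ has rational values, the count produces a basis
in which the leading part of $q$ is linear in one of the two parameters
at the centre of $w$ on a suitable model of $F$. The theorem of Amer
and Brumer on pencils of quadratic forms then shows that $q$ is
anisotropic at a divisorial valuation close to $w$
(\ref{theorem:rank1}). The remaining valuations are treated in \S3.

\section{Valuations, initial forms and models}

This section collects the known results which we need. The use of value
functions for quadratic forms goes back to Springer (\cite{springer}),
and we follow the graded point of view of Elomary and Tignol
(\cite{et}). We include the short proofs.

A {\it quadratic form} over a domain $B$ is a homogeneous polynomial of
degree $2$ over $B$, possibly singular. It is {\it anisotropic} if it
has no non-trivial zero over $B$, or equivalently over the field of
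fractions of $B$. For a field $L$ of any characteristic, $u(L)$ denotes
the supremum of the dimensions of the anisotropic forms over $L$. The
polar form of $q$ is $b_q(x,y)=q(x+y)-q(x)-q(y)$.

Valuations are written additively, with values in a totally ordered
$\Q$-vector space. A {\it real valuation} is a non-trivial valuation
with values in $\R$. For a valuation $w$ of a field $L$, put
$$\gr(L)=\gr_w(L)=\bigoplus_\gamma\
\{a\in L: w(a)\geq\gamma\}/\{a\in L: w(a)>\gamma\}.$$
If $w(a)\geq\gamma$, let $[a]_\gamma$ be the class of $a$ in degree
$\gamma$. The {\it initial form} of $a\neq0$ is
$\ini_w(a)=[a]_{w(a)}$. The ring $\gr(L)$ is a domain, and it is a
{\it graded field}: its non-zero homogeneous elements are invertible. A
graded module over a graded field is free, any set of homogeneous
generators contains a basis, and dimensions multiply in towers
(\cite[Ch.~2]{tw}). If $w$ is real, then $\gr(L_w)=\gr(L)$ for the
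completion $L_w$.

Suppose that $w$ is real. A {\it value function} on an $L$-vector space
$V$ is a map $\alpha:V\to\R\cup\{\infty\}$, infinite only at $0$, with
$\alpha(ax)=w(a)+\alpha(x)$ and
$\alpha(x+y)\geq\min(\alpha(x),\alpha(y))$. The graded $\gr(L)$-module
$\gr(V)$ and the initial forms of vectors are defined as above. Vectors
whose initial forms are linearly independent over $\gr(L)$ are linearly
independent over $L$, so that $\dim_{\gr(L)}\gr(V)\leq\dim_LV$. If
$M\subset V$ is a subspace over a subfield $L_0$ of $L$, then $\gr(M)$
is a $\gr(L_0)$-submodule of $\gr(V)$.

\begin{lemma}
\label{lemma:schwarz}
Let $w$ be a real valuation of $L$ and $q$ a quadratic form on an
$L$-vector space $V$ which is anisotropic over $L_w$. Then
$\alpha=\frac12w\circ q$ is a value function on $V$ and
$w(b_q(x,y))\geq\alpha(x)+\alpha(y)$ for all $x,y\in V$.
\end{lemma}

\begin{proof}
The first assertion follows from the second, which is clear if $x$ and
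$y$ are linearly dependent. Otherwise the polynomial
$q(Xx+y)=q(x)X^2+b_q(x,y)X+q(y)$ is irreducible over $L_w$. Since $L_w$
is complete, its two roots have the same value, namely
$\alpha(y)-\alpha(x)$. Their sum is $-b_q(x,y)/q(x)$, and the
inequality follows.
\end{proof}

In the situation of (\ref{lemma:schwarz}), $\gr(V)$ always refers to
this value function.

\begin{lemma}
\label{lemma:split}
Let $L$ be complete for a discrete valuation $w$ and let $\alpha$ be a
value function on a finite dimensional $L$-vector space $M$. Then
$\dim_{\gr(L)}\gr(M)=\dim_LM$.
\end{lemma}

\begin{proof}
Choose $e_1,\dots,e_r\in M$ whose initial forms are a basis of
$\gr(M)$. We have to show that they span $M$. Let $x_0\in M$. As long
as $x_j\neq0$, there are $a_{ij}\in L$ with
$w(a_{ij})+\alpha(e_i)\geq\alpha(x_j)$ such that
$x_{j+1}=x_j-\sum_ia_{ij}e_i$ satisfies
$\alpha(x_{j+1})>\alpha(x_j)$. If some $x_j$ is zero, then $x_0$ is in
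the span of the $e_i$. If not, then $\alpha(x_j)\to\infty$, because the
finite values of $\alpha$ lie in finitely many cosets of the discrete
group $w(L^*)$. Hence the series $a_i=\sum_ja_{ij}$ converge and
$\alpha(x_0-\sum a_ie_i)=\infty$.
\end{proof}

Let $w$ be any valuation of $L$ and
$\varphi=\sum_{i\leq j}c_{ij}X_iX_j$ a quadratic form over $L$. We call
$\varphi$ {\it $w$-balanced} if all $c_{ii}$ are non-zero and
$w(c_{ij})\geq\gamma_i+\gamma_j$ for all $i\leq j$, where
$\gamma_i=\frac12w(c_{ii})$. In this case we define a quadratic form
over $\gr(L)$ by
$$\ini_w(\varphi)=\sum_{i\leq j}[c_{ij}]_{\gamma_i+\gamma_j}X_iX_j.$$
If $a_1,\dots,a_n\in L$ and $w(a_i)\geq\gamma-\gamma_i$ for all $i$,
then $w(\varphi(a_1,\dots,a_n))\geq2\gamma$ and
\begin{equation}
\label{eq:initial}
[\varphi(a_1,\dots,a_n)]_{2\gamma}=
\ini_w(\varphi)([a_1]_{\gamma-\gamma_1},\dots,[a_n]_{\gamma-\gamma_n}).
\end{equation}

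\begin{lemma}
\label{lemma:up}
Let $w$ be a real valuation of $L$ and $\varphi$ a $w$-balanced form.
If $\ini_w(\varphi)$ is anisotropic over $\gr(L)$, then $\varphi$ is
anisotropic over $L_w$.
\end{lemma}

\begin{proof}
Given a non-zero vector $(a_i)$ over $L_w$, apply (\ref{eq:initial})
with $\gamma=\min_i(w(a_i)+\gamma_i)$. The right hand side is non-zero.
\end{proof}

\begin{lemma}
\label{lemma:down}
Let $L$, $w$, $V$ and $q$ be as in (\ref{lemma:schwarz}) and let $G$ be
a graded subfield of $\gr(L)$. Let $e_1,\dots,e_n\in V$ be non-zero
vectors whose initial forms are linearly independent over $G$. Then
$\varphi=q(\sum X_ie_i)$ is $w$-balanced and $\ini_w(\varphi)$ has no
non-trivial zero in $G^n$.
\end{lemma}

\begin{proof}
By (\ref{lemma:schwarz}), $\varphi$ is $w$-balanced, with
$\gamma_i=\alpha(e_i)$. Let $\xi=(\xi_i)\in G^n$ be non-zero. Let
$\gamma$ be the least real number such that some $\xi_i$ has a non-zero
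component in degree $\gamma-\gamma_i$. For each $i$, write the
component of $\xi_i$ in degree $\gamma-\gamma_i$ as
$[a_i]_{\gamma-\gamma_i}$ with $a_i\in L$. These components belong to
$G$ and are not all zero. Hence $\sum a_ie_i$ has a non-zero class in
degree $\gamma$ of $\gr(V)$, that is,
$w(\varphi(a_1,\dots,a_n))=2\gamma$. By (\ref{eq:initial}), the
component of $\ini_w(\varphi)(\xi)$ in degree $2\gamma$ is non-zero.
\end{proof}

The next result is due to Amer and Brumer (\cite{amer}, \cite{brumer}).
We need it in characteristic $2$, where it is also known
(\cite[17.14]{ekm}), and we recall the usual argument.

\begin{theorem}
\label{theorem:amer_brumer}
Let $Q_0$ and $Q_1$ be quadratic forms in $n$ variables over a field
$k$ with no common non-trivial zero in $k^n$. Then $Q=Q_0+YQ_1$ is
anisotropic over the rational function field $k(Y)$.
\end{theorem}

\begin{proof}
Suppose that $x=\sum_{i=0}^mx_iY^i$, with $x_i\in k^n$ and $x_m\neq0$,
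is a zero of $Q$ with $m$ minimal. Put $x_{-1}=0$. The coefficient of
$Y^{2m+1}$ in $Q(x)$ gives $Q_1(x_m)=0$. Hence $c=Q(x_m)=Q_0(x_m)$ lies
in $k^*$. The coefficient of $Y^{2m}$ gives $b_{Q_1}(x_{m-1},x_m)=-c$.
Therefore $b_Q(x,x_m)$ has degree $m$ and leading coefficient $2c-c=c$.
The image $x-c^{-1}b_Q(x,x_m)x_m$ of $x$ under the reflection along
$x_m$ is then a non-trivial zero of $Q$ of degree less than $m$, a
contradiction.
\end{proof}

From now on $K$ is complete for a discrete valuation $\nu$, with
valuation ring $R$, parameter $\pi$, residue field $\kappa$ and
$\nu(\pi)=1$. We fix a finitely generated extension $F$ of $K$ of
transcendence degree one, and we let $C$ be the regular projective
curve over $K$ with function field $F$. Patching enters only through
the following theorem of Mehmeti.

\begin{theorem}[{\cite[Cor.~3.19]{mehmeti}}]
\label{theorem:mehmeti}
Suppose that $\chr(K)\neq2$. Let $q$ be an anisotropic quadratic form
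over $F$ of dimension at least $3$. Then $q$ is anisotropic over $F_w$
for some real valuation $w$ of $F$ which either extends $\nu$ or is
trivial on $K$.
\end{theorem}

Let $w$ be a valuation of $F$ extending $\nu$. If the residue of some
$t\in F$ is transcendental over $\kappa$, then $w$ restricts to the
Gauss valuation of $K(t)$. Since $F/K(t)$ is finite, $w$ is then
divisorial and $\kappa(w)$ is a function field in one variable over
$\kappa$. In general the rational rank of the value group of $w$ is one
or two, and if it is two, then $\kappa(w)$ is algebraic over $\kappa$
(\cite[3.4.3]{ep}).

By a {\it model} we mean a regular integral scheme $\XX$, proper and
flat over $R$, with function field $F$. Its generic fibre is $C$. If
$\kappa(w)$ is algebraic over $\kappa$, then the centre $P$ of $w$ on
$\XX$ is a closed point. Its local ring is regular of dimension two,
and its residue field $\kappa(P)$ is a finite extension of $\kappa$
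contained in $\kappa(w)\subset\gr_w(F)$.

\begin{lemma}
\label{lemma:model}
Let $w$ be a valuation of $F$ extending $\nu$ with $\kappa(w)$
algebraic over $\kappa$, and let $f_1,\dots,f_r\in F^*$. There are a
model $\XX$ and regular parameters $s,y$ at the centre $P$ of $w$ on
$\XX$ such that each of $\pi,f_1,\dots,f_r$ is a unit at $P$ times a
monomial $s^ay^b$, $a,b\in\Z$, and such that $f_i$ is a unit at $P$
whenever $w(f_i)=0$.
\end{lemma}

\begin{proof}
By resolution of singularities (\cite{lipman}, \cite[9.2.26]{liu}),
there is a model on which every $f_i$ defines a morphism to
$\mathbb P^1_R$ and on which the union of the supports of the divisors
of $\pi,f_1,\dots,f_r$ has strict normal crossings. This gives the
first assertion. One of $f_i$, $f_i^{-1}$ is regular at $P$, and if
$w(f_i)=0$ it does not vanish at $P$.
\end{proof}

\begin{lemma}
\label{lemma:monomial}
Let $A$ be the local ring at a closed point $P$ of a model, $s,y$
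regular parameters of $A$, and $\sigma,\tau$ positive rational numbers.
There is a divisorial valuation $w'$ of $F$ dominating $A$, with
$w'(s)=\sigma$ and $w'(y)=\tau$, such that $S=\ini_{w'}(s)$ and
$Y=\ini_{w'}(y)$ are algebraically independent over $\kappa(P)$ and the
field of fractions of $\gr_{w'}(F)$ is $\kappa(P)(S,Y)$.
\end{lemma}

\begin{proof}
After scaling, $\sigma$ and $\tau$ are integers. The ring
$$A'=A[s_1,y_1]/(s_1^\sigma-s,\ y_1^\tau-y)$$
is finite and free over $A$, and local with maximal ideal $(s_1,y_1)$
and residue field $\kappa(P)$. Hence it is regular. The powers of its
maximal ideal define a discrete valuation, for which the initial forms
of $s_1$ and $y_1$ are algebraically independent over $\kappa(P)$. Let
$w'$ be the restriction of this valuation to $F$. Then $S$ and $Y$ are
algebraically independent over $\kappa(P)$. In particular the residue
of $s^\tau/y^\sigma$ is transcendental over $\kappa$, and $w'$ is
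divisorial. Let $f\in A$ be non-zero and $N>w'(f)$. Modulo $(s,y)^N$,
$f$ is a sum of distinct monomials $s^iy^j$ with coefficients in $A^*$.
The initial forms of the terms of least value do not cancel, so
$\ini_{w'}(f)\in\kappa(P)[S,Y]$. This gives the last assertion.
\end{proof}

\section{Anisotropy - rational rank one case}

Let $w$ be an extension of $\nu$ to $F$ with values in $\Q$. The goal
of this section is to replace $w$ by a divisorial valuation without
losing the anisotropy of a given form. We first choose a model. The
choice of $y$ below is modelled on the key polynomials of MacLane
(\cite{maclane}).

\begin{lemma}
\label{lemma:good_point}
Suppose that $\kappa(w)$ is algebraic over $\kappa$ and let $N\geq1$.
There are a model $\XX$ and regular parameters $s,y$ of the local ring
$A$ at the centre $P$ of $w$ on $\XX$ with the following properties.
\begin{enumerate}
\item[(i)] $\pi\in s^\mu A^*$ for some $\mu\geq1$.
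\item[(ii)] The graded subfield $G=\kappa(P)[S,S^{-1}]$ of $\gr_w(F)$,
where $S=\ini_w(s)$, has dimension $d=\mu[\kappa(P):\kappa]$ over
$\gr(K)$, and $d>N$.
\item[(iii)] $\ini_w(y)\notin G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{lemma:split}), applied to the finite dimensional $K$-subspaces
of $F$, the dimension of $\gr_w(F)$ over $\gr(K)$ is infinite. Choose
$f_0,\dots,f_N\in F^*$ whose initial forms are linearly independent
over $\gr(K)$. Choose integers $r>0$ and $r_i$ such that
$g_i=f_i^r\pi^{-r_i}$ has value $0$. By (\ref{lemma:model}), there is a
model such that, at the centre $P$ of $w$, all $g_i$ are units and
$\pi$ is a unit times a monomial in regular parameters $s,y$.

Blow up $P$. If $w(s)<w(y)$, then $s,y/s$ are regular parameters at the
new centre, and symmetrically if $w(y)<w(s)$. The $g_i$ remain units
and $\pi$ remains a unit times a monomial. Since $w(s)/w(y)$ is
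rational, the Euclidean algorithm shows that $w(s)=w(y)$ after finitely
many such steps. Blow up once more. At the new centre $y/s$ is a unit,
and $s$ defines the exceptional curve, so that $s$ is part of a regular
system of parameters. We call this centre $P$ and this system $s,y$.
Then (i) holds.

By (i), $G$ contains $\gr(K)=\kappa[\ini_w(\pi)^{\pm1}]$. The products
of $1,S,\dots,S^{\mu-1}$ with a basis of $\kappa(P)$ over $\kappa$ form
a basis of $G$ over $\gr(K)$. Since $A$ is factorial and
$f_i^r\in s^{\mu r_i}A^*$, each $f_i$ is a unit times a power of $s$.
Hence $\ini_w(f_i)\in G$ for all $i$, and $d>N$.

If (iii) fails, there are $a\in A^*$ and $j\geq1$ with
$w(y-as^j)>w(y)=jw(s)$. Replace $y$ by $y-as^j$, which changes neither
the ideal $(s,y)$ nor $G$, and repeat. Suppose that this never ends.
Then $w(y)$ runs through an increasing sequence of integer multiples of
$w(s)$, and so becomes arbitrarily large. Given a non-zero $f\in A$,
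take $y$ with $w(y)>w(f)$. Since $A/(y)$ is a discrete valuation ring
with parameter $s$ and $f\notin(y)$, we have $f=as^i+by$ with
$a\in A^*$ and $b\in A$. Thus $\ini_w(f)=\ini_w(as^i)\in G$. It follows
that $\gr_w(F)=G$, which is impossible because $G$ has finite dimension
over $\gr(K)$.
\end{proof}

At such a point, functions of degree less than $2d$ are linear in $y$,
in the following sense. For a divisor $D$ on $C$, we write $\deg(D)$
for its degree over $K$ and $H^0(D)\subset F$ for its Riemann-Roch
space.

\begin{lemma}
\label{lemma:linear}
Let $A$ be the local ring at a closed point $P$ of a model $\XX$, with
regular parameters $s,y$ such that $\pi\in s^\mu A^*$. Put
$d=\mu[\kappa(P):\kappa]$. Let $D$ be an effective divisor on $C$ and
$r\geq0$ an integer with $\deg(D)<d$ and $r\deg(D)<2d$. Then every
$f\in H^0(rD)$ can be written as
$$f=as^i+bs^jy,\qquad a,b\in A^*\cup\{0\},\quad i,j\in\Z.$$
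\end{lemma}

\begin{proof}
For $g\in A\setminus(s)$, let $\ord(g)$ be the order of the image of
$g$ in the discrete valuation ring $A/(s)$. Let $E$ be an effective
divisor on $C$. The closures of its points, taken with the same
multiplicities, form an effective Cartier divisor $\overline E$ on
$\XX$ which is finite and flat over $R$ of degree $\deg(E)$. A local
equation $g$ of $\overline E$ at $P$ is prime to $s$, and
\begin{equation}
\label{eq:degree}
\deg(E)\geq\dim_\kappa A/(g,\pi)=\mu\dim_\kappa A/(g,s)=d\ord(g).
\end{equation}
In particular $P$ does not lie on $\overline D$.

Let $f\in H^0(rD)$ be non-zero. Every height one prime of $A$ other
than $(s)$ corresponds to a point of $C$ outside $D$. Hence $f=s^jg$
with $j\in\Z$ and $g\in A\setminus(s)$, and $g$ is a local equation of
$\overline E$, where $E$ is the divisor of zeros of $f$ on $C$. Since
$\deg(E)\leq r\deg(D)<2d$, (\ref{eq:degree}) gives $\ord(g)\leq1$. If
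$\ord(g)=0$, then $g$ is a unit and we are done. If $\ord(g)=1$, reduce
modulo $y$ to write $g=as^i+by$ with $a\in A^*\cup\{0\}$, $i\geq1$ and
$b\in A$. Then $\ord(by)=1$, so $b$ is a unit.
\end{proof}

\begin{theorem}
\label{theorem:rank1}
Let $w$ be an extension of $\nu$ to $F$ with values in $\Q$, and $q$ a
quadratic form over $F$ which is anisotropic over $F_w$. Then $q$ is
anisotropic over $F_{w'}$ for some divisorial valuation $w'$.
\end{theorem}

\begin{proof}
We may assume that $\kappa(w)$ is algebraic over $\kappa$, since
otherwise $w$ is itself divisorial. Let $n=\dim(q)$, and give $V=F^n$
the value function of (\ref{lemma:schwarz}). Choose an effective
divisor $D$ on $C$, of degree $\delta>0$, such that the coefficients of
$q$ lie in $H^0(D)$. By the Riemann-Roch theorem, there is an integer
$c\geq0$ with $\dim_KH^0(mD)\geq m\delta-c$ for all $m\geq0$. Take $A$,
$P$, $s$, $y$, $G$ and $d$ as in (\ref{lemma:good_point}), with
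$$d>n(2\delta+c).$$
Put $m=\lfloor d/\delta\rfloor-1$. Then $\delta<d$,
$(2m+1)\delta<2d$ and $m\delta>d-2\delta$.

Consider the $K$-subspace $M=H^0(mD)^n$ of $V$. By (\ref{lemma:split}),
$$\dim_{\gr(K)}\gr(M)=\dim_KM>n(d-2\delta-c)>(n-1)d.$$
Since $G$ has dimension $d$ over $\gr(K)$, the $G$-submodule of
$\gr(V)$ generated by $\gr(M)$ has dimension at least $n$ over $G$.
Hence there are non-zero $e_1,\dots,e_n\in M$ whose initial forms are
linearly independent over $G$. Let $\varphi=q(\sum X_ie_i)$. By
(\ref{lemma:down}), $\varphi$ is $w$-balanced and $\ini_w(\varphi)$ has
no non-trivial zero in $G^n$.

Let $w'$ be the divisorial valuation of (\ref{lemma:monomial}) with
$w'(s)=w(s)$ and $w'(y)=w(y)$. Since $\ini_w(s)$ has non-zero degree,
$G$ is a Laurent polynomial ring over $\kappa(P)$, and we identify it
with the subring $\kappa(P)[S,S^{-1}]$ of $\gr_{w'}(F)$. Put
$\theta=\ini_w(y)$ and $Y=\ini_{w'}(y)$. Neither of them lies in $G$.

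Let $f$ be a non-zero coefficient of $\varphi$. Then
$f\in H^0((2m+1)D)$, so $f=as^i+bs^jy$ as in (\ref{lemma:linear}). Each
of the two terms has the same value for $w$ as for $w'$. If both terms
are non-zero, their initial forms cannot cancel for either valuation,
because $\theta\notin G$ and $Y\notin G$. Hence $w(f)=w'(f)$, and
$$\ini_w(f)=\rho_0+\rho_1\theta,\qquad
\ini_{w'}(f)=\rho_0+\rho_1Y$$
with the same $\rho_0\in\{0,\bar aS^i\}$ and
$\rho_1\in\{0,\bar bS^j\}$. It follows that $\varphi$ is $w'$-balanced
and that there are quadratic forms $Q_0,Q_1$ over $G$ with
$$\ini_w(\varphi)=Q_0+\theta Q_1,\qquad
\ini_{w'}(\varphi)=Q_0+YQ_1.$$

By the first equality, $Q_0$ and $Q_1$ have no common non-trivial zero
over $G$, and therefore none over its field of fractions
$\kappa(P)(S)$. By (\ref{theorem:amer_brumer}), $Q_0+YQ_1$ is
anisotropic over $\kappa(P)(S,Y)$, which contains $\gr_{w'}(F)$. By
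(\ref{lemma:up}), $\varphi$ is anisotropic over $F_{w'}$. In particular
$e_1,\dots,e_n$ are linearly independent over $F$, since a linear
relation among them would be a zero of $\varphi$. Thus they form a
basis of $V$, and $\varphi$ is isometric to $q$.
\end{proof}

\section{Anisotropy - rational rank two case}

Two kinds of valuations in (\ref{theorem:mehmeti}) remain: the real
extensions of $\nu$ which take an irrational value, and the valuations
trivial on $K$. In this section we reduce both to the following
statement.

\begin{prop}
\label{prop:perturb}
Let $w$ be an extension of $\nu$ to $F$ of rational rank two, not
necessarily real. Let $\varphi$ be a $w$-balanced form over $F$ with
$\ini_w(\varphi)$ anisotropic over $\gr_w(F)$. Then $\varphi$ is
anisotropic over $F_{w'}$ for some divisorial valuation $w'$.
\end{prop}

\begin{proof}
Write $\varphi=\sum_{i\leq j}c_{ij}X_iX_j$ and choose $t\in F^*$ with
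$w(t)$ and $w(\pi)$ linearly independent over $\Q$. Apply
(\ref{lemma:model}) to $t$ and the non-zero $c_{ij}$ to obtain $P$, $s$
and $y$. Then $w(s)$ and $w(y)$ are linearly independent over $\Q$.
Hence $\ini_w(s)$ and $\ini_w(y)$ are algebraically independent over
$\kappa(P)$.

If $c_{ij}\neq0$, then $c_{ij}^2/(c_{ii}c_{jj})$ is a unit at $P$ times
a monomial $s^ay^b$, and either $(a,b)=(0,0)$ or $aw(s)+bw(y)>0$. Let
$\Sigma\subset\Z^2$ consist of $(1,0)$, $(0,1)$ and the non-zero pairs
$(a,b)$ which occur in this way. The $\Q$-linear map
$(a,b)\mapsto aw(s)+bw(y)$ is positive on the finite set $\Sigma$, so
the convex hull of $\Sigma$ does not contain the origin. Hence there
are $\sigma,\tau\in\Q$ with $a\sigma+b\tau>0$ for all $(a,b)\in\Sigma$.
In particular $\sigma,\tau>0$. Let $w'$ be the corresponding valuation
of (\ref{lemma:monomial}).

By construction $\varphi$ is $w'$-balanced, and the equality
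$2w(c_{ij})=w(c_{ii})+w(c_{jj})$ holds exactly when the same equality
holds for $w'$. Thus, after identifying the initial forms of $s$ and
$y$ for the two valuations, $\ini_w(\varphi)$ and $\ini_{w'}(\varphi)$
are the same form over $\kappa(P)[S^{\pm1},Y^{\pm1}]$. By hypothesis
this form is anisotropic over that ring, hence over $\kappa(P)(S,Y)$.
We conclude by (\ref{lemma:up}).
\end{proof}

\begin{lemma}
\label{lemma:irrational}
Let $w$ be a real valuation of $F$ which extends $\nu$ and takes an
irrational value. Let $q$ be a quadratic form on $V=F^n$ which is
anisotropic over $F_w$. Then $\dim_{\gr(F)}\gr(V)=n$.
\end{lemma}

\begin{proof}
Choose $t\in F^*$ with $\rho=w(t)\notin\Q$. The non-zero terms of a
Laurent polynomial in $t$ over $K$ have distinct values. So $t$ is
transcendental over $K$, and every non-zero Laurent polynomial is a
monomial times $1+g$ with $g\in K[t,t^{-1}]$ and $w(g)>0$. Let $L$ be
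the closure of $K(t)$ in $F_w$. It follows that $K[t,t^{-1}]$ is dense
in $L$ and that $\gr(L)=\gr(K)[T,T^{-1}]$, where $T=\ini_w(t)$. The
degree $r=[F_w:L]$ is finite.

Regard $W=F_w^n$ as a vector space of dimension $nr$ over $L$, and fix
coordinates $x_1,\dots,x_{nr}$ on it. Let $\alpha=\frac12w\circ q$.
The map $\Phi=N_{F_w/L}\circ q$ is given by a homogeneous polynomial of
degree $h=2r$ over $L$, and $w(\Phi(x))=h\alpha(x)$ since $L$ is
complete. All norms on $W$ are equivalent, so there is a constant $c_0$
with $\alpha(x)\leq c_0+\min_iw(x_i)$ for all $x\in W$. Choose a
homogeneous polynomial $\Psi$ of degree $h$ over $K[t,t^{-1}]$ such
that all coefficients of $\Phi-\Psi$ have value greater than $hc_0$.
Then
$$w(\Psi(x))=h\alpha(x)\quad\text{for all }x\in W.$$
Let $c$ be a positive integer such that the exponents of $t$ in $\Psi$
lie in $[-hc,hc]$.

The finite values of $\alpha$ lie in $\Q+\Q\rho$. For $a,b\in\Q$, call
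$b$ the {\it slope} of $a+b\rho$. Let $M_m\subset W$ be the
$K$-subspace of vectors whose coordinates are polynomials in $t$ of
degree less than $m$. It has dimension $nrm$. For a non-zero
$x\in M_m$, the exponents of $t$ in $\Psi(x)$ lie in $[-hc,hm+hc]$.
Hence the slope of $\alpha(x)$ lies in $[-c,m+c]$.

Let $\xi_1,\dots,\xi_k$ be a homogeneous basis of $\gr(W)$ over
$\gr(L)$. The elements $T^j\xi_i$, $j\in\Z$, form a homogeneous basis
over $\gr(K)$. The degrees of $\gr(K)$ have slope $0$. So $\gr(M_m)$ is
contained in the span of those $T^j\xi_i$ whose degree has slope in
$[-c,m+c]$, and there are at most $k(m+2c+1)$ of them. By
(\ref{lemma:split}), $nrm\leq k(m+2c+1)$ for all $m$. Therefore
$$nr\leq k=\dim_{\gr(F)}\gr(W)\cdot\dim_{\gr(L)}\gr(F).$$
The two factors are at most $n$ and $r$ respectively, so the first one
equals $n$. Finally $\gr(V)=\gr(W)$, because $V$ is dense in $W$.
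\end{proof}

\begin{theorem}
\label{theorem:rank2}
Suppose that $\chr(K)\neq2$. Let $w$ be a real valuation of $F$ which
either extends $\nu$ and takes an irrational value, or is trivial on
$K$. Let $q$ be a quadratic form over $F$ which is anisotropic over
$F_w$. Then $q$ is anisotropic over $F_{w'}$ for some divisorial
valuation $w'$.
\end{theorem}

\begin{proof}
In the first case, (\ref{lemma:irrational}) gives a basis of $F^n$,
$n=\dim(q)$, whose initial forms are linearly independent over
$\gr(F)$. By (\ref{lemma:down}) with $G=\gr(F)$, the expression of $q$
in this basis satisfies the hypotheses of (\ref{prop:perturb}).

Suppose that $w$ is trivial on $K$. Its ring $B$ is the local ring of a
closed point of $C$. The residue field $K'$ of $B$ is finite over $K$,
hence complete for a discrete valuation $\nu'$ extending $\nu$. Let $t$
be a parameter of $B$. Then $q$ is isometric to
$\varphi=\varphi_0\perp t\varphi_1$, where $\varphi_0$ and $\varphi_1$
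are diagonal forms with entries in $B^*$. Since $\chr(K')\neq2$,
Hensel's lemma shows that their reductions $\bar\varphi_0$ and
$\bar\varphi_1$ are anisotropic over $K'$. By (\ref{lemma:split}) and
(\ref{lemma:down}), after a linear change of variables each
$\bar\varphi_i$ is $\nu'$-balanced with anisotropic initial form. We
lift these changes of variables to $B$ and apply them to $\varphi_0$
and $\varphi_1$.

Define a valuation $w_1$ of $F$, with values in $\Q^2$ ordered
lexicographically, by $w_1(at^i)=(i,\nu'(\bar a))$ for $a\in B^*$. It
extends $\nu$, it has rational rank two, and
$\gr_{w_1}(F)=\gr(K')[T,T^{-1}]$ with $T=\ini_{w_1}(t)$. Every element
of $tB$ has larger value than every element of $B^*$. Hence $\varphi$
is $w_1$-balanced and
$$\ini_{w_1}(\varphi)=\ini_{\nu'}(\bar\varphi_0)\perp
T\ini_{\nu'}(\bar\varphi_1).$$
On non-zero vectors the first summand takes non-zero values of even
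order in $T$, and the second takes non-zero values of odd order. So
$\ini_{w_1}(\varphi)$ is anisotropic, and (\ref{prop:perturb}) applies
to $w_1$ and $\varphi$.
\end{proof}

\section{Hasse principle and $u$-invariant}

\begin{theorem}
\label{theorem:hasse}
Let $K$ be a field of characteristic different from $2$, complete for a
discrete valuation with arbitrary residue field. Let $F$ be the
function field of a curve over $K$ and $q$ a quadratic form over $F$ of
dimension at least $3$. If $q$ is isotropic over $F_w$ for every
divisorial valuation $w$, then $q$ is isotropic over $F$.
\end{theorem}

\begin{proof}
If $q$ is anisotropic, then it is anisotropic over $F_w$ for some $w$
as in (\ref{theorem:mehmeti}). Either (\ref{theorem:rank1}) or
(\ref{theorem:rank2}) applies to $w$ and gives a divisorial valuation
$w'$ with $q$ anisotropic over $F_{w'}$.
\end{proof}

To pass to the $u$-invariant we use two classical facts (cf.\
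\cite{springer}, \cite{mmw}).

\begin{lemma}
\label{lemma:classical}
{\rm(i)} If a field $L$ has a discrete valuation $w$ with residue field
$k$, then $u(L)\geq u(L_w)=2u(k)$.

{\rm(ii)} If $k$ is a field of characteristic $2$ with $[k:k^2]$
finite, then $[k:k^2]\leq u(k)\leq2[k:k^2]$.
\end{lemma}

\begin{proof}
(i) Let $t\in L$ be a parameter, with $w(t)=1$. If $\varphi$ is a lift
to the valuation ring of $L$ of an anisotropic form over $k$, then
$w(\varphi(x))=2\min_iw(x_i)$ for every vector $x$ over $L_w$. Hence
$\varphi\perp t\varphi$ is anisotropic over $L_w$, and both $u(L)$ and
$u(L_w)$ are at least $2u(k)$. Conversely, let $q$ be anisotropic over
$L_w$. By (\ref{lemma:split}) and (\ref{lemma:down}), we may assume
that $q$ is $w$-balanced with anisotropic initial form. After scaling
the variables, each $\gamma_i$ is $0$ or $\frac12$. The restriction of
$\ini_w(q)$ to the variables with $\gamma_i=0$ is an anisotropic form
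over $k$, and its restriction to the other variables is $\ini_w(t)$
times such a form. Thus $\dim(q)\leq2u(k)$.

(ii) If $(a_i)$ is a basis of $k$ over $k^2$, then $\sum a_iX_i^2$ is
anisotropic. Conversely, let $q$ be anisotropic over $k$. The form
$b_q$ is alternating, so it vanishes identically on a subspace of
dimension at least $\frac12\dim(q)$. The values of $q$ on a basis of
this subspace are linearly independent over $k^2$.
\end{proof}

\begin{theorem}
\label{theorem:formula}
For $K$ and $F$ as in (\ref{theorem:hasse}), we have
$$u(F)=2\sup_wu(\kappa(w)),$$
where $w$ runs over the divisorial valuations of $F$.
\end{theorem}

\begin{proof}
By (\ref{lemma:classical}), $u(F)\geq u(F_w)=2u(\kappa(w))$ for every
divisorial $w$. By (\ref{theorem:hasse}), an anisotropic form over $F$
of dimension $n\geq3$ stays anisotropic over some such $F_w$, so that
$n\leq2u(\kappa(w))$. For $n\leq2$ this inequality holds for every
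divisorial $w$, and such valuations exist by (\ref{lemma:monomial}).
\end{proof}

\begin{theorem}
\label{theorem:u}
Let $K$ be a field of characteristic $0$, complete for a discrete
valuation whose residue field $\kappa$ has characteristic $2$ and
finite degree over $\kappa^2$. Then the function field $F$ of any curve
over $K$ satisfies
$$4[\kappa:\kappa^2]\leq u(F)\leq8[\kappa:\kappa^2].$$
\end{theorem}

\begin{proof}
Let $w$ be a divisorial valuation of $F$. Since $\kappa(w)$ is a
function field in one variable over $\kappa$, we have
$[\kappa(w):\kappa(w)^2]=2[\kappa:\kappa^2]$
(\cite[A.V.135, Cor.~3]{bourbaki}). By (\ref{lemma:classical}),
$2[\kappa:\kappa^2]\leq u(\kappa(w))\leq4[\kappa:\kappa^2]$. Now apply
(\ref{theorem:formula}).
\end{proof}

\begin{remark}
\label{remark:sharp}
Neither bound can be improved. Let $\kappa=k(t_1,\dots,t_r)$ with $k$
perfect of characteristic $2$, so that $[\kappa:\kappa^2]=2^r$, and let
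$K$ be the field of fractions of a Cohen ring of $\kappa$. For $w$
divisorial, $\kappa(w)$ is finitely generated of transcendence degree
$r+1$ over $k$. If $k$ is algebraically closed, then
$u(\kappa(w))\leq2^{r+1}$ by (\cite{lang}), and so $u(F)=4\cdot2^r$ for
every $F$. If $k=\F_2$, then a chain of $r+1$ discrete valuations leads
from $\kappa(w)$ to a finite field. By (\ref{lemma:classical}),
$u(\kappa(w))\geq2^{r+2}$, and so $u(F)=8\cdot2^r$ for every $F$.
\end{remark}

Following (\cite{hhk}), let $u_s(k)$ be the least $N\in\R\cup\{\infty\}$
such that $u(E)\leq N$ for all finite extensions $E$ of $k$ and
$u(E)\leq2N$ for all finite extensions $E$ of $k(t)$. For
$\chr(\kappa)\neq2$ the next statement is (\cite[4.10]{hhk}).

\begin{cor}
\label{cor:strong}
If $K$ is as in (\ref{theorem:hasse}) and $\kappa$ is its residue
field, then $u_s(K)=2u_s(\kappa)$.
\end{cor}

\begin{proof}
We get $u_s(K)\leq2u_s(\kappa)$ from (\ref{lemma:classical}) for finite
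extensions of $K$ and from (\ref{theorem:formula}) for finite
extensions of $K(t)$. By lifting minimal polynomials, one realises
every finite extension of $\kappa$ (resp.\ $\kappa(t)$) as the residue
field of a discrete valuation on a finite extension of $K$ (resp.\
$K(t)$). The reverse inequality then follows from
(\ref{lemma:classical}).
\end{proof}

We also get an explicit form, in degree two and for $p=2$, of the bound
on symbol lengths in (\cite[4.2]{ps15}).

\begin{cor}
For $F$ as in (\ref{theorem:u}), every element of $H^2(F,\mu_2)$ is a
sum of at most $4[\kappa:\kappa^2]-1$ symbols.
\end{cor}

\begin{proof}
By Merkurjev's theorem (\cite[Ch.~VIII]{ekm}), a non-zero element is
the Clifford invariant of an anisotropic form of some dimension $2m>0$
and trivial discriminant. It is therefore a sum of $m-1$ symbols
(cf.\ \cite[Ch.~V]{lam}), and $m\leq4[\kappa:\kappa^2]$ by
(\ref{theorem:u}).
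\end{proof}

Both (\ref{theorem:mehmeti}) and the argument of \S2 are specific to
curves. They leave open the following question, to which Leep
(\cite{leep}) gave a positive answer for finite $\kappa$.

\begin{question}
Let $K$ and $\kappa$ be as in (\ref{theorem:u}) and let $E$ be a
finitely generated extension of $K$ of transcendence degree $m\geq2$.
Is $u(E)\leq2^{m+2}[\kappa:\kappa^2]$?
\end{question}

\end{document}
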